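\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\Mis}{Mis}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\KL}{KL}

\title{Optimal convergence rate of the surface tension, microstructure and polynomial delocalization for $\nabla\phi$ systems with non-convex potential}
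\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study gradient interfaces in a box of side $N$ in $\Z^d$, $d\ge2$, with tilted boundary conditions. For semi-concave potentials of quadratic growth which are bounded perturbations of convex ones, we prove that the surface tension converges at rate $N^{-2/3}$, at every temperature and every tilt. The exponent is optimal. For the Biskup--Koteck\'y potential and an interval of axial tilts, the correction is exactly of order $N^{-2/3}$, the interface breaks up into flat and tilted regions whose common boundary has area of order $N^{d-2/3}$, and it deviates from the boundary plane by order $N^{2/3}$ in every dimension. This derives the Kohn--M\"uller scaling law from a nearest-neighbour Gibbs measure at positive temperature.
\end{abstract}

\section{Introduction}

\subsection{The setup}

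Let $d\ge2$ and $\Lambda_N=\{1,\dots,N\}^d$. An interface is a height function $\phi:\Z^d\to\R$. Bonds $b=(x,x+e_i)$, $1\le i\le d$, are counted once, and $\nabla\phi(b)=\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. The finite volume Gibbs measure with tilt $u\in\R^d$ is
\[
\nu_{N,u}(\dd\phi)=\frac1{Z_N(u)}\exp\Big\{-\sum_{b\cap\Lambda_N\ne\emptyset}U(\nabla\phi(b))\Big\}\prod_{x\in\Lambda_N}\dd\phi(x),
\qquad \phi(x)=u\cdot x\ \text{ off }\Lambda_N .
\]
The inverse temperature is absorbed into $U$. The finite and infinite volume surface tensions are
\[
\sigma_N(u)=-N^{-d}\log Z_N(u),\qquad \sigma(u)=\lim_{N\to\infty}\sigma_N(u).
\]
The potential $U\in C^2(\R)$ need not be even. We assume that for some $A,B,C_2>0$ and some convex function $V$,
\begin{equation}\tag{A0}
U(s)\ge As^2-B,
\end{equation}
\begin{equation}\tag{A1}
U''\le C_2\qquad\text{and}\qquad |U-V|\le B .
\end{equation}
There is no smallness condition: if $U$ satisfies these assumptions, so does $\beta U$ for every $\beta>0$. They imply $U(s)\le C(1+s^2)$ and $|U'(s)|\le C(1+|s|)$. Our main example is the potential of Biskup and Koteck\'y \cite{BK},
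\begin{equation}\label{BK}
U(s)=-\log\big(e^{-s^2/2}+z\,e^{-qs^2/2}\big),\qquad q>1,\ z>0 .
\end{equation}

\subsection{General definitions and notation}

For finite $\Lambda\subset\Z^d$, $\partial\Lambda$ is the set of sites of $\Lambda$ with a neighbour outside $\Lambda$. The perimeter $\Per(\A)$ of a subset $\A$ of a cube is the number of bonds of the cube with exactly one endpoint in $\A$. We use the isoperimetric inequality in a cube \cite{BL}: if $\A$ fills at most half of it, then $|\A|^{(d-1)/d}\le C_d\Per(\A)$. Constants $C_d$ depend only on $d$. Constants $c,C$ may also depend on the potential and the tilt, but never on the volume. For functions on bonds, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ are the $\ell^2$ norm and scalar product.

An \emph{$\ell$-block} is a cube $\ell y+\Lambda_\ell\subset\Lambda_N$, $y\in\Z^d$. For $h>0$ and $\A\subset\Lambda_N$ put
\[
\Mis_{\ell,h}(\phi,\A)=N^{-d}\sum_{\ell\text{-blocks }Q}\Big|\sum_{x\in Q}\big(\nabla_1\phi(x)-h1_\A(x)\big)\Big| .
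\]
We call $\A$ an \textbf{$(\ell,h)$-pattern} of $\phi$ if $\Mis_{\ell,h}(\phi,\A)\le h/100$. This says that, after averaging at scale $\ell$, the slope in direction $e_1$ is close to $h$ on $\A$ and close to $0$ off $\A$.

\subsection{Results}

For uniformly convex $U$, Funaki and Spohn \cite{FS} proved that the tilt determines the ergodic gradient Gibbs measure. In this case $\phi-u\cdot x$ is localized for $d\ge3$ \cite{BLL}, and $\sigma_N$ converges at an algebraic rate (Dario \cite{Da}; see also \cite{AD}). In the Gaussian case the rate is $1/N$.

For non-convex $U$, most known results identify regimes in which the convex picture survives. Cotar and Deuschel \cite{CD} obtained uniqueness, decay of covariances, a Gaussian scaling limit and strict convexity of $\sigma$ at high temperature; see also \cite{CDM}. Low temperature and small tilt are treated in \cite{AKM,ABKM}. At zero tilt the potential \eqref{BK} can have two ergodic phases \cite{BK,Bu}. Even so, at zero tilt large classes of monotone potentials are localized for $d\ge3$ (Sellke \cite{Se}) and scale to the Gaussian free field (Biskup and Spohn \cite{BS}; Buchholz, Cotar and Schweiger \cite{BCS}). The last two papers single out non-zero tilt as a hard open problem, the obstacle being the mean of the field given the auxiliary conductances. For general non-convex $U$ the limit $\sigma$ is known to exist \cite{Sh,KL}, but we know of no rate.

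Continuum elasticity suggests what should replace the convex picture. Kohn and M\"uller \cite{KM} studied a two-well elastic energy with a surface term and affine boundary data. Oscillations of amplitude $R$ in a sample of size $N$ cost $1/R$ per unit volume in surface energy and $R^2/N^2$ in elastic energy. The optimum is $R\asymp N^{2/3}$, and it is realized by branched twins; see also Conti \cite{Co}. Lattice two-well energies have been studied at zero temperature, for instance in \cite{KLR}. We know of no derivation of this law from a Gibbs measure at positive temperature.

Our first result says that the Kohn--M\"uller rate is an upper bound for all potentials in our class, whatever their phase diagram.

\begin{thm}[Rate of convergence]\label{T1}
Let $U$ satisfy (A0) and (A1). There is a constant $C$, depending only on $d$, $U$ and an upper bound for $|u|$, such that for all $N\ge1$
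\[
-CN^{-1}\le\sigma_N(u)-\sigma(u)\le CN^{-2/3}.
\]
\end{thm}

Our second result shows that this rate is attained, and describes the interface when it is.

\begin{thm}[Microstructure and delocalization]\label{T2}
Let $d\ge2$ and $q\ge q_0(d)$. There are $z_c>0$ and $h_1>0$ with the following property. Let $0<h_*\le h_1$, let $U$ be given by \eqref{BK} with $z=z_c\,e^{h_*^2/(2d)}$, and let $u=te_1$ with $h_*/4\le t\le3h_*/4$. Then there are $c,C>0$ and $\ell\in\mathbb N$ such that for all large $N$
\begin{equation}\label{a}
cN^{-2/3}\le\sigma_N(u)-\sigma(u)\le CN^{-2/3}.
\end{equation}
Moreover, with $\nu_{N,u}$-probability at least $1-\exp(-N^{d-2/3})$,
\begin{enumerate}
\item[(i)] $\displaystyle cN^{2/3}\le\Big(N^{-d}\sum_{x\in\Lambda_N}(\phi(x)-u\cdot x)^2\Big)^{1/2}\le CN^{2/3}$;
\item[(ii)] $\phi$ has an $(\ell,h_*)$-pattern of perimeter at most $CN^{d-2/3}$, and each of its $(\ell,h_*)$-patterns has perimeter at least $cN^{d-2/3}$.
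\end{enumerate}
\end{thm}

Here $z_c\asymp q^{1/(2d)}$ is a point where a stiff and a soft phase coexist at zero tilt. By (ii), the interface consists of nearly flat and of tilted regions, whose ratio of volume to surface is of order $N^{2/3}$. By (i), localization fails polynomially in every dimension. This happens for a smooth, even, monotone potential which at zero tilt is localized for $d\ge3$ and has a Gaussian scaling limit.

For Theorem \ref{T1} the phases are unknown, so one cannot write down a branched configuration. Instead we repeatedly replace two independent interfaces by their pointwise minimum and maximum. This costs free energy only where they cross, and it confines the interface to a strip of width $R$ at cost $C/R$. Exchanging parts of two surfaces is the idea behind Sheffield's cluster swapping \cite{Sh}, where the potential is convex. The variational formulation we use also appears in \cite{Sh,Da}.

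For Theorem \ref{T2} we must show that phase boundaries have a positive cost. At zero tilt this follows from chessboard estimates, as in \cite{KS,BK}. A tilt destroys reflection positivity in the direction $e_1$. The main new step, Proposition \ref{fold}, shows that the chessboard estimate nevertheless survives a small tension. The last step adapts the interpolation argument of \cite{KM}.

Some natural questions remain open. Theorem \ref{T2} is restricted to small tilts along an axis, because we use reflections in the other directions. We do not prove that the pattern branches in a self-similar way, although \eqref{E1} below shows that its amplitude decreases towards the lateral faces. We also do not split the deviation in (i) into its mean and its fluctuation.

Section 2 contains the sorting inequality, and Section 3 the proof of Theorem \ref{T1}. Section 4 introduces the representation by stiff and soft bonds. Section 5 proves the chessboard estimate under tension, and Section 6 proves Theorem \ref{T2}.

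\section{Sorting Two Interfaces}

The key result of this section is Lemma \ref{sort}. Subsection 2.1 collects the properties of the free energy functional which we need to state and apply it.

\subsection{The free energy of a random field}

Fix $u$, and write $\psi=\phi-u\cdot x$ and $\sigma=\sigma(u)$. For a random field $\psi$ with a density on a finite set $\Lambda$, let $\Ent(\psi)$ be its differential entropy and
\[
G_\Lambda(\psi)=\sum_{(x,x+e_i)\subset\Lambda}\E\,U(u_i+\nabla_i\psi(x))-\Ent(\psi).
\]
This functional is convex in the law of $\psi$. Entropy is subadditive, and additive for independent fields. For deterministic $\rho$, (A1) gives
\begin{equation}\label{semi}
G_\Lambda(\psi+\rho)+G_\Lambda(\psi-\rho)\le2G_\Lambda(\psi)+C_2|\nabla\rho|^2 .
\end{equation}
By \emph{noise} we mean independent variables, uniform on $[-\frac12,\frac12]$. Noise has entropy zero. By (A1), adding noise to an endpoint of a bond raises its expected energy by at most $C$.

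A field on a box $\Lambda$ is \emph{pinned} if $|\psi|\le1$ on $\partial\Lambda$. For a pinned field,
\begin{equation}\label{coer}
\E|\nabla\psi|^2\le C(G_\Lambda(\psi)+C|\Lambda|).
\end{equation}
This follows from (A0) on applying $\Ent(X)\le\delta\E X^2+C(\delta)$, with small $\delta$, to the increments in direction $e_1$.

\begin{lemma}\label{low}
The limit $\sigma$ exists, $\sigma_N\ge\sigma-C/N$, and for every rectangular box $\Lambda$ and every field $\psi$,
\begin{equation}\label{lowb}
G_\Lambda(\psi)\ge\sigma|\Lambda|-C\sum_{x\in\partial\Lambda}(1+\E\psi(x)^2).
\end{equation}
If $\psi$ is pinned on $\Lambda_N$, then $N^d\sigma_N\le G_{\Lambda_N}(\psi)+CN^{d-1}$.
\end{lemma}

\begin{proof}
By the Gibbs variational principle, $M^d\sigma_M$ is the minimum of expected energy minus entropy over laws on $\R^{\Lambda_M}$. This gives the last statement. Now fill $\Lambda_M$ with independent translates of $\psi$ and put noise on the remaining sites. A bond $(x,y)$ which is not inside a translate costs at most $C(1+\psi(x)^2+\psi(y)^2)$. This proves \eqref{lowb} with $\limsup_M\sigma_M$ in place of $\sigma$. Applying it to a sample of $\nu_{N,u}$ surrounded by a shell of noise gives $\limsup_M\sigma_M\le\sigma_N+C/N$.
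\end{proof}

A \emph{stationary field} is a bounded, translation invariant random field on $\Z^d$. For such a field put
\[
F(\psi)=\lim_{M\to\infty}M^{-d}G_{\Lambda_M}(\psi),\qquad g(\psi)=\sum_{i=1}^d\E(\nabla_i\psi(0))^2 .
\]
The specific entropy equals $\inf_MM^{-d}\Ent(\psi|_{\Lambda_M})$. Hence $F$ is convex in the law, and it is weakly lower semicontinuous among fields with a common bound. As in \eqref{coer}, $g\le C(F+C)$, and $F\ge\sigma$ by \eqref{lowb}. Define the \emph{cost of confinement}
\[
\Phi(R)=\inf\{F(\psi)-\sigma:\ \psi\text{ stationary},\ |\psi|\le R\}.
\]
Independent uniform variables show that $\Phi(R)\le C(1+1/R)$. Moreover $\Phi(R)\to0$ as $R\to\infty$. To see this, condition $\nu_{N,u}$ on $\max|\psi|\le D$ with $D$ large, surround it by noise, tile $\Z^d$ with independent copies, and translate the tiling at random.

\subsection{The sorting inequality}

Let $\omega(a,b)=1_{\{ab<0\}}(1+|a-b|^{1/2})+(1+|a|+|b|)^{-2}$. Then
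\begin{equation}\label{omega}
\int_\R\omega(a+\xi,b+\xi)\,\dd\xi\le C(1+|a-b|)^{3/2}.
\end{equation}

\begin{lemma}[Sorting]\label{sort}
Let $S\subset\Lambda$ be finite. Let $\psi$ on $\Lambda$ and $\chi$ on $S$ be independent bounded fields of finite entropy. Assume that $\chi\ge t$ for some $t\in[-\infty,\infty)$, and that $\psi\le\chi$ at the sites of $S$ with a neighbour in $\Lambda\setminus S$. Put $Y=\psi-\chi$ on $S$, and $\psi\wedge\chi=\psi$ off $S$. Then
\begin{multline*}
G_\Lambda(\psi\wedge\chi)+G_S(\psi\vee\chi)\le G_\Lambda(\psi)+G_S(\chi)+C|\partial S|\\
+C\sum_{(x,y)\subset S}\E\big[\omega(Y(x),Y(y));\ \psi(x)\vee\psi(y)\ge t\big].
\end{multline*}
The sum of the squared gradients of the two fields does not increase. The same statements hold with the order of $\R$ reversed.
\end{lemma}

\begin{proof}
Call a bond $(x,y)\subset S$ \emph{crossed} if $Y(x)Y(y)<0$. On all other bonds the pair of gradients is unchanged. On a crossed bond the two new gradients lie between the old ones and have the same sum. So the sum of a convex function over the pair does not increase, and by (A1) the energy increases by at most $4B$. A crossed bond satisfies the event $I_{xy}=\{\psi(x)\vee\psi(y)\ge t\}$.

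On each set where the signs of $Y$ are prescribed, sorting is a permutation of coordinates. Therefore
\[
\Ent(\psi)+\Ent(\chi)\le\Ent(\psi\wedge\chi)+\Ent(\psi\vee\chi)+H,
\]
where $H$ is the Shannon entropy of the signs given the two sorted fields. The signs are determined by their values on $\partial S$ and by which bonds are crossed. The sorted fields determine $|Y|$, and also $I_{xy}$ because $\chi\ge t$. Hence they determine
\[
\pi=\tfrac12(1+|Y(x)|+|Y(y)|)^{-2}1_{I_{xy}} .
\]
The conditional entropy of the indicator that $(x,y)$ is crossed is at most its cross entropy with respect to the Bernoulli law with parameter $\pi$. This is at most $\E[\log(1/\pi);\text{crossed}]+2\E\pi$. On a crossed bond $|Y(x)|+|Y(y)|=|Y(x)-Y(y)|$, so this is at most $C\E[\omega;I_{xy}]$.
\end{proof}

\begin{cor}\label{stat}
Let $\psi,\chi$ be independent stationary fields with $\chi\ge t$, and let $\xi$ be independent of them and uniform on $[0,w]$. Put $\psi'=\psi\wedge(\chi+\xi)$ and $\chi'=(\psi-\xi)\vee\chi$. Then $g(\psi')+g(\chi')\le g(\psi)+g(\chi)$, and
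\[
F(\psi')+F(\chi')\le F(\psi)+F(\chi)+\frac Cw\big(1+g(\psi)+g(\chi)\big)\,\PP(\psi(0)\ge t)^{1/4}.
\]
\end{cor}

\begin{proof}
Apply Lemma \ref{sort} to $\psi-\xi$ and $\chi$ on $S=\Lambda=\Lambda_M$ for fixed $\xi$. Average over $\xi$, using the convexity of $G$, \eqref{omega}, and H\"older's inequality with exponents $4/3$ and $4$. Then let $M\to\infty$.
\end{proof}

\section{Rate of Convergence of the Surface Tension}

Theorem \ref{T1} is proved in two steps. Subsection 3.1 bounds the cost of confinement. Subsection 3.2 imposes the boundary condition by induction on the scale. Subsection 3.3 lists some potentials to which the theorem applies.

\subsection{Step 1: Confinement to a strip}

\begin{prop}\label{conf}
$\Phi(R)\le C/R$ for all $R>0$.
\end{prop}

\begin{proof}
Fix $R>0$, and let $m=72$ and $\alpha(R)=1+\sup_{r\le R}r\Phi(r)<\infty$.

\emph{Reducing the variance.} Choose a stationary $\psi_0$ with $F(\psi_0)\le\sigma+\min(1,1/R)$. Then $g(\psi_0)\le C$, and $|\psi_0|\le D$ for some $D\ge R$. Given $\psi_n$, apply Corollary \ref{stat} to two independent copies $\psi,\chi$ of it, with $w=2D$ and $t=-\infty$. Let $\psi_{n+1}$ be $\psi'$ or $\chi'$, with probability $\frac12$ each. The bound $D$ and the mean are preserved, $g$ does not increase, and $F$ increases by at most $C/D$. With $Y=\psi-\chi$ we have
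\[
\psi'^2+\chi'^2=\psi^2+\chi^2-2\xi(Y-\xi)_+ .
\]
So the variances $v_n$ of $\psi_n(0)$ satisfy
\[
v_{n+1}=v_n-\frac{\E Y(0)_+^3}{12D}\le v_n-\frac{v_n^{3/2}}{12D},\qquad\text{whence}\qquad v_{n+1}^{-1/2}\ge v_n^{-1/2}+\frac1{24D}.
\]
Stop after $\lceil24m^4D/R\rceil$ steps and subtract the mean. By Chebyshev's inequality the resulting stationary field satisfies
\begin{equation}\label{soft}
F(\psi)\le\sigma+C/R,\qquad g(\psi)\le C,\qquad\PP(|\psi(0)|\ge R)\le m^{-8}.
\end{equation}

\emph{Removing the tails.} For $n\ge0$ let $r_n=2^{-n}R$, $m_n=4^nm$, $t_0=R$ and $t_{n+1}=t_n+4r_n$, so that $t_n\uparrow9R$. Suppose that $\psi$ is stationary, with $g(\psi)\le C$ and $p:=\PP(\psi(0)\ge t_n)\le m_n^{-8}$.

Choose a stationary $\chi_0$ with values in $[t_n,t_n+2r_n]$, $F(\chi_0)\le\sigma+\alpha(R)/r_n$ and $g(\chi_0)\le C$. The last bound is automatic if $r_n\le1$. If $r_n>1$, it follows from $\Phi(r_n)\le C$. Take independent copies $\psi_j$ of $\psi$ and independent $\xi_j$, uniform on $[0,r_n]$, and set
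\[
\psi_j'=\psi_j\wedge(\chi_{j-1}+\xi_j),\qquad\chi_j=(\psi_j-\xi_j)\vee\chi_{j-1},\qquad1\le j\le m_n .
\]
Let $\psi'$ be $\psi_j'$ for a uniformly chosen $j$. We have $\chi_j\ge t_n$ and $g(\chi_j)\le Cm_n$. Sum Corollary \ref{stat} over $j$, use $F(\chi_{m_n})\ge\sigma$, and divide by $m_n$. This gives
\[
F(\psi')\le F(\psi)+\frac{\alpha(R)}{r_nm_n}+\frac{Cm_np^{1/4}}{r_n}\le F(\psi)+2^{-n}\frac{\alpha(R)+C}{mR},\qquad g(\psi')\le g(\psi)+\frac C{m_n}.
\]
If $\psi'_j(0)\ge t_{n+1}$, then $\psi_j(0)\ge t_n$, and also $\psi_i(0)\ge t_n$ for some $i<j$. Hence $\PP(\psi'(0)\ge t_{n+1})\le m_np^2\le m_{n+1}^{-8}$.

We can therefore iterate, starting from \eqref{soft}, and $g$ stays bounded. Since $\psi_j\wedge t_n\le\psi_j'\le\psi_j$, the fields keep a common bound and the law of $\psi(0)\wedge0$ does not change. A weak limit point is bounded above by $9R$. We then remove the lower tail in the same way, which preserves this upper bound. By lower semicontinuity,
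\[
\Phi(9R)\le\frac CR+\frac{4\alpha(R)}{mR},\qquad\text{so}\qquad9R\,\Phi(9R)\le C+\tfrac12\alpha(R).
\]
Taking suprema gives $\alpha(9R)\le C+\frac12\alpha(9R)$. Thus $\alpha$ is bounded.
\end{proof}

\subsection{Step 2: Imposing the boundary condition}

\noindent\textbf{Proof of Theorem \ref{T1}.}
The lower bound is in Lemma \ref{low}. Let $K=(4d)^3$. For $N$ a power of $K$, let $E(N)$ be the positive part of
\[
\inf\big\{N^{-d}G_{\Lambda_N}(\chi)-\sigma:\ \chi\text{ pinned},\ |\chi|\le N^{2/3}\big\}.
\]
Noise shows that $E(N)\le C$. We claim that for $N\ge K^2$
\begin{equation}\label{rec}
E(N)\le\frac{2d}KE(N/K)+CN^{-2/3}.
\end{equation}
Since $2dK^{-1/3}=\frac12$, this implies $E(N)\le CN^{-2/3}$.

Put $\ell=N/K$ and $R=N^{2/3}$, and let $M\to\infty$ along multiples of $N$. By Proposition \ref{conf} there is a field $\psi$ on $\Lambda_M$ with
\[
|\psi|\le R,\qquad\E|\nabla\psi|^2\le CM^d,\qquad G_{\Lambda_M}(\psi)\le(\sigma+C/R+o(1))M^d .
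\]
We modify it once for each direction $i=1,\dots,d$. The aim is to make $|\psi|\le1$ on the layers $x_i\in\{jN,jN+1\}$, $0<j<M/N$, which we call \emph{central}.

Let $S$ be the union of the slabs $\{x\in\Lambda_M:jN-\ell<x_i\le jN+\ell\}$, so that $|S|\le2M^d/K$. On the $\ell$-blocks which make up $S$, place independent copies of a field which is nearly optimal for $E(\ell)$. Call the result $\chi$. Then
\[
G_S(\chi)\le(\sigma+E(\ell)+C/\ell)|S|,
\]
and $\E|\nabla\chi|^2\le C|S|$ by \eqref{coer}. Moreover $|\chi|\le R$, and $|\chi|\le1$ on the central layers of every direction.

Let $\rho_0(x_i)$ equal $3R$ on the two central layers of each slab and $-3R$ on its two outermost layers, and interpolate linearly. Put $\rho=\rho_0+\xi$, with $\xi$ uniform on $[-R,R]$. Let $\rho_\pm\ge0$ be the positive and negative parts of $\rho$, with $\rho_+=0$ off $S$. Define $\psi'$ to be
\[
(\psi+\rho_+)\wedge(\chi+\rho_-)\qquad\text{or}\qquad(\psi-\rho_+)\vee(\chi-\rho_-),
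\]
with probability $\frac12$ each. Then $\psi'=\chi$ on the central layers, and $\psi'=\psi$ on the outermost layers and off $S$. At each site one of $\rho_\pm$ vanishes. Hence $|\psi'|\le R$, and the bound $|\psi'|\le1$ persists on the central layers of the earlier directions.

Apply Lemma \ref{sort} with $t=-\infty$, for fixed $\xi$ and each choice of sign. The other sorted field is bounded by $CR$, and on the outermost layers it equals $\chi$ plus a constant. By \eqref{lowb}, applied to each slab after subtracting this constant, its free energy is at least $\sigma|S|-CM^d/N-o(M^d)$. Now average over the sign using \eqref{semi}, and over $\xi$ using \eqref{omega}. We obtain $\E|\nabla\psi'|^2\le CM^d$ and
\[
G_{\Lambda_M}(\psi')\le G_{\Lambda_M}(\psi)+|S|\Big(E(\ell)+\frac C\ell+\frac{CR^2}{\ell^2}\Big)+M^d\Big(\frac CR+\frac CN+o(1)\Big).
\]
Each of $1/\ell$, $R^2/\ell^2$, $1/R$ and $1/N$ is at most $CN^{-2/3}$.

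After $d$ modifications the field is pinned on every $N$-block which does not meet $\partial\Lambda_M$. By subadditivity of entropy, the free energies of all $N$-blocks add up to at most $G_{\Lambda_M}+CM^d/N$. The blocks which meet $\partial\Lambda_M$ contribute at least $-o(M^d)$, since the field is bounded. Choosing the best interior block proves \eqref{rec}.

For general $N$, partition $\Lambda_N$ greedily into cubes of side $K^j\le N$, largest first. The cubes of side $K^j$ cover at most $dK^{j+1}N^{d-1}$ sites. Put independent, nearly optimal pinned fields on these cubes. The result is pinned, and its free energy is at most
\[
\sigma N^d+CN^{d-1}\sum_{K^j\le N}K^{j/3}\le\sigma N^d+CN^{d-2/3}.
\]
Lemma \ref{low} completes the proof. \qed

\subsection{Examples}

(a) The potential \eqref{BK} satisfies $U''\le q$ and $|U(s)-s^2/2|\le\log(1+z)$.

\noindent(b) Let $U=U_0+U_1$, with $0<C_1\le U_0''$, $U_1'$ bounded and $U''\le C_2$. This includes the potentials of \cite{CD} whose perturbation has an integrable second derivative, now at every temperature. It also includes multi-well potentials which are uniformly convex outside a compact set and have $U''$ bounded. To check (A1), take for $V$ the convex envelope of $U$. At the two ends of an interval on which $U>V$, the values of $U'$ agree. So its length is at most $2\|U_1'\|_\infty/C_1$, and $U-V$ is bounded because $U''\le C_2$.

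\section{Stiff/Soft Representation}

From now on $U$ is given by \eqref{BK}. Subsection 4.1 replaces the tilt by a tension on a torus. Subsection 4.2 controls the gradients orthogonal to the tension. Subsection 4.3 locates the coexistence of the two phases.

\subsection{The tension ensemble}

Let $\T=(\Z/L\Z)\times(\Z/M\Z)^{d-1}$ with $L\ge M$, and put $n=M^{d-1}$. Bonds in direction $e_1$ are \emph{vertical}, the other bonds are \emph{horizontal}, and the sets $\{x_1=\text{const}\}$ are \emph{layers}. Let $\cV$ be the space of bond fields
\[
\eta_i(x)=\nabla_i\psi(x)+v\,\delta_{i1},\qquad\psi:\T\to\R,\quad\psi(0)=0,\quad v\in\R,
\]
with the measure $\dd\eta=\dd(Lv)\prod_{x\ne0}\dd\psi(x)$. These are the curl-free fields whose horizontal periods vanish.

As in \cite{BK}, each bond carries a conductance $\kappa_b=q$ (\emph{stiff}) or $\kappa_b=1$ (\emph{soft}). Let $|\kappa|$ be the number of stiff bonds. For a bond field $f$, the \emph{tension}, let
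\[
Z(f)=\sum_\kappa z^{|\kappa|}\int_\cV\exp\Big\{\langle f,\eta\rangle-\frac12\sum_b\kappa_b\eta_b^2\Big\}\dd\eta,
\]
and let $\PP_f,\E_f$ refer to the corresponding law of $(\eta,\kappa)$. A number $h$ stands for the tension which equals $h$ on vertical bonds and $0$ on horizontal bonds. Given $\kappa$, the field $\eta$ is Gaussian, and its mean $\bar\eta$ is the maximizer in
\begin{equation}\label{Ef}
\cE_f(\kappa)=\max_{\eta\in\cV}\Big\{\langle f,\eta\rangle-\frac12\sum_b\kappa_b\eta_b^2\Big\}\in\big[0,\tfrac12|f|^2\big].
\end{equation}
The weight of $\kappa$ under the tension $f$ is $e^{\cE_f(\kappa)}$ times its weight under zero tension.

Let $u=te_1$. For a law $\nu$ on $\R^{\Lambda_N}$ define its excess free energy
\[
\Delta(\nu)=\sigma_N(u)-\sigma(u)+N^{-d}\KL(\nu|\nu_{N,u}),
\]
where $\KL$ is relative entropy. We build a law $\nu^\T$ as follows. Place independent samples of $\phi-u\cdot x$ on as many translates of $\Lambda_N$ by $(N+1)\Z^d$ as fit into the torus, separated by one layer of sites. Put noise on all other sites except the origin, and let $Lv-Lt$ be noise. Finally sample $\kappa$ given $\eta$ as under $\PP_h$. Computing energy and entropy gives, as $M\to\infty$,
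\begin{equation}\label{trial}
\KL(\nu^\T|\PP_h)\le\log Z(h)+|\T|\big(\sigma(te_1)-ht+\Delta(\nu)+C/N+o(1)\big).
\end{equation}

\begin{lemma}[Pressure]\label{press}
The function $t\mapsto\sigma(te_1)$ is convex. As $M\to\infty$, uniformly in $L\ge M$,
\[
|\T|^{-1}\log Z(h)\to p(h):=\sup_t\big(ht-\sigma(te_1)\big).
\]
\end{lemma}

\begin{proof}
For convexity, take nearly optimal stationary fields for two axial tilts, and alternate independent samples of them on thick slabs orthogonal to $e_1$. The two affine functions are joined into a continuous function of $x_1$, so the seams have a negligible cost. A random translation gives a stationary field for the averaged tilt, and we use $F\ge\sigma$.

The lower bound on $Z(h)$ follows from \eqref{trial}. For the upper bound we may restrict to $|\eta|^2\le C|\T|$, so that $|v|\le C$. Let $\Sigma$ be the set of sites with some coordinate equal to $0$. It is connected and $|\Sigma|\le d|\T|/M$. Classify configurations by $\lfloor Lv\rfloor$ and by $\lfloor\psi\rfloor$ on $\Sigma$. The increments of $\lfloor\psi\rfloor$ along a spanning tree of $\Sigma$ have $\ell^1$ norm at most $C|\T|/\sqrt M$, so there are $e^{o(|\T|)}$ classes.

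Choose the heaviest class and the best value of $v$ in it. Sample $\psi$ from the resulting conditional law and add a global noise variable. Tile $\Z^d$ with independent copies of this field on the fundamental box. Across a seam, the gradient differs from the periodic one by at most $2$. By Cauchy--Schwarz this changes the energy by $o(|\T|)$ per tile. After a random translation we have a stationary field for the tilt $ve_1$, and therefore $\sigma(ve_1)\le hv-|\T|^{-1}\log Z(h)+o(1)$.
\end{proof}

\subsection{Gaussian domination}

We use H\"older's inequality for Schatten norms, $|\Tr(A_1\cdots A_m)|\le\prod_j\|A_j\|_{p_j}$ if $\sum_j1/p_j=1$; see \cite{Si}. The next lemma is the argument of Fr\"ohlich, Simon and Spencer \cite{FSS}, run in a single direction.

\begin{lemma}\label{GD}
Let $\tau$ be a tension on vertical bonds which depends only on $x_1$. Let $f$ be supported on the bonds of one direction $i\ge2$. Then $\E_\tau e^{\langle f,\eta\rangle}\le e^{|f|^2/2}$.
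\end{lemma}

\begin{proof}
Replace the weight of each bond $b$ of direction $i$ by
\[
k_{f_b}(\eta_b)=e^{-(\eta_b-f_b)^2/2}\big(1+ze^{-(q-1)\eta_b^2/2}\big).
\]
This multiplies $Z(\tau)$ by $e^{-|f|^2/2}\E_\tau e^{\langle f,\eta\rangle}$. The bracket is the Fourier transform of a positive measure, so $|\hat k_{f_b}|\le\hat k_0$.

Fix $v$, and replace the condition $\psi(0)=0$ by a factor $e^{-\epsilon\sum\psi^2}$. The modified partition function is then $\Tr\prod_{j=1}^MW\cK_j$. Here $W$ is multiplication by the weight of a slice $\{x_i=j\}$, which does not depend on $j$, and $\cK_j$ is a convolution operator. By the Fourier bound, $\cK_j=\cK^{1/2}O_j\cK^{1/2}$, where $\cK$ corresponds to $f=0$ and $\|O_j\|\le1$. By H\"older's inequality the trace is at most $\Tr(\cK^{1/2}W\cK^{1/2})^M$, its value at $f=0$. Let $\epsilon\to0$ and integrate over $v$.
\end{proof}

We shall often pass from linear to quadratic forms. Suppose that $\E e^{\langle f,X\rangle}\le e^{\beta+|f|^2}$ for all $f$, and that $Q$ is a symmetric matrix with $0\le Q\le1$. Averaging over a centred Gaussian $f$ with covariance $Q/4$ gives
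\begin{equation}\label{quad}
\log\E e^{\langle X,QX\rangle/8}\le\beta+\tfrac12\Tr Q,\qquad\text{hence}\qquad\E\langle X,QX\rangle\le8\beta+4\Tr Q .
\end{equation}

\subsection{Phase coexistence}

A unit cube $x+\{0,1\}^d$ is \emph{bad} if it has both stiff and soft bonds. We use the chessboard estimate (\cite{FILS}, \cite[Section 5]{Bi}) in the following form. Suppose that a measure on $\T$ is invariant and reflection positive for the planes $\{x_i=j\}$, $j\in\Z$, $i\in I$, and that the corresponding sides of $\T$ are even. These planes cut $\T$ into $m$ cells. If each event $E_y$ depends on the cell $y$, then
\[
\PP\Big(\bigcap_yE_y\Big)\le\prod_y\PP(\text{the reflections of }E_y\text{ occur in all cells})^{1/m}.
\]
This applies to $\PP_0$ with $I=\{1,\dots,d\}$, and to $\PP_h$ with $I=\{2,\dots,d\}$. Indeed, given the variables on the two reflection planes (for $i\ge2$, including their relative height), the two halves are independent mirror images in law. From now on $M$ is even and large, depending on $q$.

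\begin{lemma}\label{bad}
There is $\eps_0=\eps_0(d,q)$, tending to $0$ as $q\to\infty$, such that $\PP_0(\text{all cubes are bad})\le\eps_0^{|\T|}$ for all $z>0$. Moreover, there is $z_M$ with $C_d^{-1}\le z_Mq^{-1/(2d)}\le C_d$ at which $\PP_0(|\kappa|\ge d|\T|/2)=\frac12$.
\end{lemma}

\begin{proof}
Write $z=\zeta q^{1/(2d)}$. The all soft and all stiff configurations have weights at least $C_d^{-|\T|}$ and $C_d^{-|\T|}\zeta^{d|\T|}$, respectively.

Now fix $\kappa$, and let $\mathfrak b$ be its number of bad cubes. For $o\in\{\pm1\}^d$ let $n_o(x)$ be the number of stiff bonds among $\{x,x+o_ie_i\}$, $1\le i\le d$. Then $\sum_xn_o(x)=|\kappa|$. Every bad cube has a corner at which its bonds are not all of one type. So for some $o$ we have $0<n_o<d$ at no fewer than $2^{-d}\mathfrak b$ sites.

Let each $x$ with $n_o(x)>0$ choose one of these stiff bonds, and delete the bonds which wrap around the torus. We obtain a forest with at least
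\[
|\kappa|/d+\mathfrak b/(d2^d)-d|\T|/M
\]
bonds. Extend it to a spanning tree of the fundamental box and add one wrapping vertical bond. The values of $\eta$ on these bonds are coordinates on $\cV$ with Jacobian $1$. Dropping all other bonds from the integral, we see that the weight of $\kappa$ is at most
\[
C_d^{|\T|}\,\zeta^{|\kappa|}\,q^{-\mathfrak b/(d2^{d+1})}.
\]
Summing over $\kappa$ gives the first claim. It also shows that $\PP_0(|\kappa|\ge d|\T|/2)$ is above $\frac12$ for $\zeta\ge C_d$ and below $\frac12$ for $\zeta\le C_d^{-1}$. Continuity in $z$ gives the second claim.
\end{proof}

For the rest of this subsection $L=M$. Let $z_c$ be a limit point of $z_M$, and let $p_c$ be the pressure at $z=z_c$, $h=0$.

\medskip\noindent\textbf{Contours.}
Put $s(x)=1$ if $x$ is incident to a stiff bond, and $s(x)=-1$ otherwise. A bond \emph{disagrees} if $s$ differs at its endpoints. Such a bond touches a bad cube. A bond touches at most $2^{d+1}$ cubes, and a cube touches at most $d2^{d+1}$ bonds. Consequently, if
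\begin{equation}\label{P1}
\PP(\text{all cubes in }\mathcal B\text{ are bad})\le\Theta\,(e^2\eps_0)^{|\mathcal B|}\qquad\text{for all }\mathcal B,
\end{equation}
then
\begin{equation}\label{P2}
\PP(\text{all bonds in }D\text{ disagree})\le\Theta\,\eps^{|D|}\qquad\text{for all }D,
\end{equation}
where $\eps=\eps(d,q)\ge e^2\eps_0$ tends to $0$ as $q\to\infty$. By Lemma \ref{bad} and the chessboard estimate, both bounds hold for $\PP_0$ with $\Theta=1$.

Fix a cube $\Lambda$ in the torus, viewed without wrapping bonds. Its \emph{contours} are the components of the set of disagreeing bonds in $\Lambda$, where two bonds are adjacent if they lie in a common plaquette. At most $C_d^k$ connected sets of size $k$ contain a given bond. A contour $\gamma$ meets each plaquette in an even number of bonds, so it is the edge boundary of a subset of $\Lambda$. Let $\Int\gamma$ be the smaller of this subset and its complement. Then $|\Int\gamma|\le C_d|\gamma|^2$, and
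\[
s=s_\infty\prod_\gamma(-1)^{1_{\Int\gamma}}\qquad\text{on }\Lambda,
\]
for a constant sign $s_\infty$.

Finally, under the tension $h$ define
\begin{equation}\label{D}
\cD(\kappa)=\frac12\sum_b\kappa_b\Big(\bar\eta_b-\frac{h_b}{\kappa_b}\Big)^2=\frac{h^2}2\sum_{b\text{ vertical}}\frac1{\kappa_b}-\cE_h(\kappa).
\end{equation}
The second equality uses $\sum_b\kappa_b\bar\eta_b^2=\langle h,\bar\eta\rangle=2\cE_h$.

\begin{lemma}[Coexistence]\label{coex}
Let $\delta>0$ and $q\ge q_0(d,\delta)$. For $z=z_ce^{a/d}$ with $0\le a\le1$, and for $|h|\le1$,
\[
\big|p(h)-p_c-\max(a,h^2/2)\big|\le\delta(a+h^2),\qquad\limsup_{M\to\infty}|\T|^{-1}\log\E_he^{\cD}\le2\delta(a+h^2).
\]
\end{lemma}

\begin{proof}
\emph{Lower bound on $p(h)$.} Work at $z_M$ and zero tension, with $\Lambda$ the whole fundamental box. By \eqref{P1}, \eqref{P2} and Markov's inequality, with probability at least $0.8$ both $\sum_\gamma|\gamma|^{10}$ and the number of bad cubes are at most $C_d\eps|\T|$. On this event $|\kappa|\ge d(1-C_d\eps)|\T|$ if $s_\infty=1$, and $|\kappa|\le C_d\eps|\T|$ if $s_\infty=-1$. By the choice of $z_M$, each of the two cases has probability at least $0.3$. Replacing $z_M$ by $z_c$ changes weights by $e^{o(|\T|)}$ along a subsequence. Since $\cE_h\ge0$, the first case gives $p(h)\ge p_c+a(1-C_d\eps)$.

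In the second case, choose a site in each cluster of stiff bonds in $\Lambda$. Let $x^*$ be the chosen site in the cluster of $x$, and put $\xi(x)=x_1^*-x_1$. No contour cuts a non-trivial cluster, and $s=1$ on it, so it lies in some $\Int\gamma$. Hence
\[
\sum\xi^2\le\sum\xi^4\le\sum_\gamma|\Int\gamma|^5\le C_d\eps|\T| .
\]
The field $\eta_i=h(\delta_{i1}+\nabla_i\xi)$ belongs to $\cV$ and vanishes on the stiff bonds of $\Lambda$. By Cauchy--Schwarz, the wrapping bonds contribute $o(|\T|)$ to $\sum\kappa\eta^2$. Also $\langle h,\eta\rangle=h^2|\T|$ and $|\eta|^2=h^2(|\T|+|\nabla\xi|^2)$. Inserting this field in \eqref{Ef} gives $p(h)\ge p_c+\frac12h^2(1-C_d\eps)$.

\emph{Upper bounds.} By \eqref{D}, $Z(h)\E_he^{\cD}$ equals the partition function at $(z_c,0)$ times the expectation, at $(z_c,0)$, of
\[
\exp\Big\{\frac ad|\kappa|+\frac{h^2}2\sum_{b\text{ vertical}}\frac1{\kappa_b}\Big\}.
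\]
Assign the bonds $(x,x+e_i)$ to the cube $x+\{0,1\}^d$. A cube which is not bad contributes at most $\max(a,h^2/2)+h^2/q$ to the exponent. A bad cube contributes at most $a+h^2$. Write $e^{(a+h^2)\mathfrak b}$ as a product over cubes, expand it, and use \eqref{P1}. We obtain
\[
|\T|^{-1}\log\big(Z(h)\E_he^\cD\big)\le p_c+\max(a,h^2/2)+h^2/q+C_d\eps(a+h^2)+o(1).
\]
Since $\cD\ge0$, this and the lower bound give both claims.
\end{proof}

\section{Chessboard Estimate under Tension}

The aim of this section is to prove \eqref{P1} for $\PP_h$ when $h$ is small. Reflection in a layer reverses the tension, so it produces a folded interface. Subsection 5.1 formulates the problem with transfer operators. Subsection 5.2 shows that folding gains at most a bounded amount of free energy per unit area.

\subsection{Transfer operators and main result}

The state of a layer consists of its heights modulo constants and the conductances of its horizontal bonds. Define a kernel $T_h$ between the states of two consecutive layers as follows. Take the square roots of the weights of the two layers, multiply by the weight of the vertical bonds between them, sum over the vertical conductances, and integrate over the relative height. Let $B_h$ be the same kernel, restricted to the event that all $n$ cubes between the two layers are bad. For $|h|\le1$ both operators have Hilbert--Schmidt norm at most $C^n$. Moreover
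\[
T_h^*=T_{-h},\qquad B_h^*=B_{-h},\qquad Z(h)=\Tr T_h^L .
\]
By Lidskii's theorem, which identifies the trace with the sum of the eigenvalues \cite{Si}, the spectral radius of $T_h$ is $\limsup_LZ(h)^{1/L}$. Let $r$ be twice this radius, and let $r_0=\|T_0\|$. By \eqref{Ef} and Lemma \ref{press},
\begin{equation}\label{r}
C^{-n}\le r_0\le r=e^{n(p(h)+o(1))}\qquad(M\to\infty).
\end{equation}

Let $W_l$ consist of the vertical bonds between layers $0$ and $l$ and the horizontal bonds in layers $1,\dots,l-1$. For $f$ supported on $W_l$, let $T^{(l)}_{h,f}$ be the transfer operator from layer $0$ to layer $l$ with tension $h+f$. Then
\begin{equation}\label{norms}
\|T^{(l)}_{h,f}\|\le r_0^l\,e^{|f|^2+h^2ln},\qquad\|B_h\|\le\eps_0^n\,r_0\,e^{h^2n}.
\end{equation}
Indeed, for either operator $O$ we have $\|O\|^{2j}\le\Tr(O^*O)^j$. The right side is a partition function on a torus with a reflected tension, restricted in the second case to the event that all cubes are bad. Remove the tension by \eqref{Ef}, use Lemma \ref{bad} in the second case, and let $j\to\infty$.

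\begin{prop}[Folding]\label{fold}
There is $h_0=h_0(d,q)\in(0,1]$ such that $\|T_h^w\|\le e^nr^w$ for all $z>0$, $|h|\le h_0$ and $w\ge0$.
\end{prop}

The point is that the prefactor is uniform in $w$ and independent of $q$.

\begin{cor}\label{cheq}
For $|h|\le h_0$ and $L=M$, the bounds \eqref{P1} and \eqref{P2} hold for $\PP_h$ with $\Theta=e^{o(|\T|)}$.
\end{cor}

\begin{proof}
Apply the chessboard estimate in the horizontal directions. The cells are the $n$ vertical columns of cubes. If $\mathcal B$ has $k$ cubes in a column, the reflected event has unnormalized weight equal to the trace of a product of $k$ factors $B_h$ and $M-k$ factors $T_h$. Estimate two consecutive factors in Hilbert--Schmidt norm. The remaining factors $T_h$ form at most $k+1$ runs. By \eqref{r}, \eqref{norms} and Proposition \ref{fold}, the trace is at most $C^n(e^2\eps_0)^{nk}r^M$. Take $n$-th roots and multiply over the columns. Finally, $C^nr^M/Z(h)=e^{o(|\T|)}$ by \eqref{r} and Lemma \ref{press}.
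\end{proof}

\subsection{Proof of Proposition \ref{fold}}

Let $J\ge2$ be a large integer, to be chosen in terms of $d$ and $q$, and let $h_0=1/J$. Since $r$ exceeds the spectral radius, the maximum
\[
\Gamma=\max_{w\ge0}\ \frac1n\log\big(\|T_h^w\|/r^w\big)
\]
is attained. Let $w$ attain it. We must show that $\Gamma\le1$. If $w\le J$, this follows from \eqref{norms}. So assume $w>J$, and put $S=T_h^w$.

Take $L=4jw$, where $j\to\infty$ with $M$ and $w$ fixed. Let $\tau$ be the vertical tension which equals $h$ for $0\le x_1<w$, equals $-h$ for $w\le x_1<2w$, and has period $2w$. Let $\tau'=-\tau$ for $0\le x_1<2jw$, and $\tau'=\tau$ elsewhere. Then
\[
Z(\tau)=\|S\|_{4j}^{4j},\qquad Z(\tau')=\Tr\big[(S^*S)^j(SS^*)^j\big]\le\|S^2\|^2\,\|S\|_{4j-4}^{4j-4}.
\]
As $k\to\infty$, the ratio $\|S\|_k^k/\|S\|^k$ tends to the multiplicity of the top singular value. Since $w$ is a maximizer,
\[
\limsup_{j\to\infty}\frac{Z(\tau')}{Z(\tau)}\le\frac{\|S^2\|^2}{\|S\|^4}\le e^{-2\Gamma n}.
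\]
On the other hand $\log(Z(\tau')/Z(\tau))\ge\E_\tau[\cE_{\tau'}-\cE_\tau]$ by Jensen's inequality. It therefore suffices to prove that for large $j$
\begin{equation}\label{goal}
\E_\tau[\cE_\tau-\cE_{\tau'}]\le2n .
\end{equation}
In the rest of the proof $\E=\E_\tau$.

\medskip\noindent\textbf{Moments near a fold.}
Let $l\le J+M$. Let $f$ be supported on $W_l$, and only on its vertical bonds if $l>w$. We claim that for large $j$, uniformly in $f$,
\begin{equation}\label{sub}
\E e^{\langle f,\eta\rangle}\le2e^{|f|^2+h^2ln}.
\end{equation}
Inserting $f$ changes finitely many of the factors $S,S^*$ in $Z(\tau)$. Each of them is replaced by an operator $T^{(l')}_{\pm h,f'}T_{\pm h}^{w-l'}$, where $f'$ is the relevant part of $f$ and the lengths $l'$ add up to $l$. By the maximality of $w$ we have $\|T_{\pm h}^{w-l'}\|\le r^{-l'}\|S\|$. So by \eqref{norms} the new factor has norm at most $e^{|f'|^2+h^2l'n}\|S\|$. H\"older's inequality now gives \eqref{sub}, as above.

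\medskip\noindent\textbf{The conditional mean.}
Near layer $0$ write $\eta=\nabla\phi$ and $\bar\eta=\nabla m$. Up to an additive constant, $m=\E[\phi|\kappa]$. Since $\tau$ is constant on the vertical bonds of $W_J$, the function $m$ is $\kappa$-harmonic in layers $1,\dots,J-1$. It thus minimizes $\sum_{W_J}\kappa|\nabla m|^2$ given its values on layers $0$ and $J$.

Let $\Pi$ be the orthogonal projection in $\ell^2(W_J)$ onto the gradients of functions which are harmonic, for unit conductances, in layers $1,\dots,J-1$. Its rank is at most $2n$, and $\Pi\bar\eta$ is the gradient of the harmonic function with the boundary values of $m$. By minimality, Jensen's inequality, \eqref{sub} and \eqref{quad},
\begin{equation}\label{mean}
\E\sum_{b\in W_J}\bar\eta_b^2\le q\,\E|\Pi\bar\eta|^2\le q\,\E|\Pi\eta|^2\le C_d\,qn .
\end{equation}
In particular there is a deterministic layer $0<x_0<J$ whose horizontal bonds contribute at most $C_dqn/J$ to the left side.

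Let $\hat m(x_1,k)$ be the unitary Fourier transform of $m$ in the horizontal variables, and let $\lambda_k^2=\sum_{i\ge2}|e^{\mathrm ik_i}-1|^2$. We claim that
\begin{equation}\label{trace}
\E\sum_{k\ne0}\lambda_k|\hat m(x_0,k)|^2\le C_d\,qnJ^{-1/4}.
\end{equation}
For the modes with $\lambda_k>J^{-3/4}$ use $\lambda_k\le J^{3/4}\lambda_k^2$ and the choice of $x_0$.

For the other modes we may replace $m$ by $\phi$, by Jensen's inequality. Consider a non-empty dyadic shell $K_\theta=\{k:\theta/2<\lambda_k\le\theta\}$ with $\theta\le J^{-3/4}$. It has at most $C_d\theta n$ elements. With $l=J+\lceil\theta^{-1/3}\rceil$, write
\[
\hat\phi(x_0,k)=\frac1l\sum_{y=0}^{l-1}\hat\phi(y,k)+\sum_{y=0}^{l-2}c_y\,\hat\eta_1(y,k)=:X_k+X_k',\qquad|c_y|\le1 .
\]
The quantity $l\sum_{K_\theta}\lambda_k^2|X_k|^2$ is a sum over $i\ge2$ of squared norms of projections of $\eta_i$, each of rank $|K_\theta|$. By Lemma \ref{GD} and \eqref{quad}, its mean is at most $C_d\theta n$. The quantity $l^{-1}\sum_{K_\theta}|X_k'|^2$ is a quadratic form in $\eta_1$ of norm at most $1$ and trace at most $|K_\theta|$. By \eqref{sub} and \eqref{quad}, its mean is at most $C_d(\theta+h^2l)n$. Together these give
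\[
\frac1n\,\E\sum_{k\in K_\theta}\lambda_k|\hat\phi(x_0,k)|^2\le C_d\Big(\frac1l+\theta^2l+\theta h^2l^2\Big)\le C_d\big(J^{-1/2}\theta^{1/6}+\theta^{1/3}\big).
\]
In the last step we used $|h|\le1/J$ and $\theta^{4/3}J\le1$. Summing over the shells proves \eqref{trace}.

\medskip\noindent\textbf{Unfolding.}
Define a real function $\rho$ by
\[
\hat\rho(x_1,k)=\hat m(x_0,k)\,(1-\lambda_k|x_1-x_0|)_+\quad(k\ne0),\qquad\hat\rho(x_1,0)=0 .
\]
It is supported within distance $M$ of layer $x_0$, and it has mean zero on every layer. The function $m-\rho$ is constant on layer $x_0$, and $|\nabla\rho|^2\le C_d\sum_k\lambda_k|\hat m(x_0,k)|^2$. Add to $\rho$ the function defined in the same way at layer $x_0'=x_0+2jw$. Since $\tau$ has period $2w$, the same estimates hold there.

Put $\eta'=\bar\eta-\nabla\rho$. As $\bar\eta$ is the maximizer in \eqref{Ef},
\[
\langle\tau,\eta'\rangle-\frac12\sum\kappa\eta'^2=\cE_\tau-\frac12\sum\kappa(\nabla\rho)^2 .
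\]
Let $\eta''$ be obtained from $\eta'$ by changing the sign on all bonds between layers $x_0$ and $x_0'$. Since $\eta'$ vanishes on the horizontal bonds of these two layers, $\eta''\in\cV$. Clearly $\sum\kappa\eta''^2=\sum\kappa\eta'^2$. Moreover $\tau'\eta''=\tau\eta'$, except on the vertical bonds with $0\le x_1<x_0$ or $2jw\le x_1<x_0'$, where the sign is opposite. The layer sums of $\nabla_1\rho$ vanish. So by Cauchy--Schwarz and \eqref{mean}, these exceptional bonds cost at most $C_d|h|(Jn\cdot qn)^{1/2}$ in expectation. Using $\eta''$ as a test field for $\cE_{\tau'}$, and then \eqref{trace}, we obtain
\[
\E[\cE_\tau-\cE_{\tau'}]\le C_d\,n\big(q^2J^{-1/4}+q^{1/2}J^{-1/2}\big).
\]
For $J$ large this is \eqref{goal}. \qed

\section{Microstructure and Delocalization}

Subsection 6.1 shows that a small excess free energy forces a small amplitude and a pattern of small perimeter. Subsection 6.2 shows that amplitude and perimeter cannot both be too small, and completes the proof of Theorem \ref{T2}.

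Fix a small $\delta=\delta(d)$, to be specified below, and let $q$ be large. Put $h_1=h_0/2$, and let $h_*$, $z$ and $t$ be as in Theorem \ref{T2}. Thus $a=h_*^2/2$ in Lemma \ref{coex}. Let $h$ be a subgradient of $t'\mapsto\sigma(t'e_1)$ at $t$. Then
\begin{equation}\label{h}
p(h)=ht-\sigma(te_1)\qquad\text{and}\qquad|h-h_*|\le41\delta h_* .
\end{equation}
To see the inequality, note that $y=h/h_*$ minimizes the convex function $(p(h_*y)-p_c-th_*y)/h_*^2$. By Lemma \ref{coex}, on $|y|\le2$ this function is within $5\delta$ of $\frac12\max(1,y^2)-(t/h_*)y$. The latter exceeds its value at $y=1$ by at least $|y-1|/4$. In particular $|h|\le h_0$.

\subsection{Step 1: Consequences of a small excess}

\begin{prop}\label{trans}
There are $\ell$ and $C$ such that the following holds for every $C'<\infty$ and all $N\ge N_0(C')$. Let $\nu$ be a law with $\Delta(\nu)\le C'N^{-2/3}$, and put $\Delta'=\Delta(\nu)_++1/N$. Then a sample $\phi$ of $\nu$ can be coupled with a set $\A\subset\Lambda_N$ in such a way that
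\begin{align}
\E\sum_{x\in\Lambda_N:\,x_2=l}(\phi(x)-u\cdot x)^2&\le Cl\Delta'N^d\qquad(1\le l\le N),\label{E1}\\
\E\Per(\A)&\le C\Delta'N^d,\label{E2}\\
\E\Mis_{\ell,h_*}(\phi,\A)&\le h_*/1000 .\label{E3}
\end{align}
\end{prop}

\begin{proof}
Let $L=M$ be a large multiple of $2(N+1)$. By \eqref{trial}, \eqref{h} and Lemma \ref{press}, $\KL(\nu^\T|\PP_h)\le C\Delta'|\T|$. The entropy inequality then gives, for any $X\ge0$,
\begin{equation}\label{ent}
\E_{\nu^\T}X\le C\Delta'|\T|+\log\E_he^X .
\end{equation}
We take $(\phi,\A)$ from a uniformly chosen translate of $\Lambda_N$ in the construction of $\nu^\T$, and call these translates \emph{boxes}. There are $|\T|/(N+1)^d$ of them.

\emph{Amplitude.} On each line of direction $e_2$ in each box, consider the sum of $\eta_2$ over the first $l$ bonds, starting from the separating layer. Up to one noise variable, it equals $\phi-u\cdot x$ at the site with $x_2=l$. The squares of these sums, divided by $l$, add up to the squared norm of a projection of $\eta_2$, of rank $N^{d-1}$ per box. Lemma \ref{GD}, \eqref{quad} and \eqref{ent} give \eqref{E1}.

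\emph{The pattern.} Call a contour $\gamma$ of a box \emph{small} if $|\gamma|\le\sqrt N$, and \emph{large} otherwise. In each box put
\[
\tilde s=s\prod_{\gamma\text{ small}}(-1)^{1_{\Int\gamma}},\qquad\A=\{\tilde s=-1\}.
\]
Then
\[
\Per(\A)=\sum_{\gamma\text{ large}}|\gamma|,\qquad|\{\tilde s\ne s\}|\le C_d\sum_{\gamma\text{ small}}|\gamma|^2 .
\]
Let $X=\sum_\gamma c(\gamma)$, summed over the contours of all boxes, with weights $c(\gamma)\ge0$. Expand $e^X=\prod_\gamma(1+(e^{c(\gamma)}-1))$. Contours are disjoint, so Corollary \ref{cheq} gives
\[
\log\E_he^X\le\sum_\gamma(e^{c(\gamma)}-1)\eps^{|\gamma|}+o(|\T|),
\]
where the sum now runs over all possible contours.

For $c(\gamma)=|\gamma|1_{\{\gamma\text{ large}\}}$, the sum is at most $1$ per box when $N$ is large. With \eqref{ent}, this proves \eqref{E2}. For $c(\gamma)=N^{-1/2}|\gamma|^21_{\{\gamma\text{ small}\}}$, which is at most $|\gamma|$, the sum is at most $C_d\eps N^{d-1/2}$ per box. Hence
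\[
\E|\{\tilde s\ne s\}|\le(C_d\eps+C\sqrt N\Delta')N^d .
\]
In the same way, \eqref{P1} shows that the expected density of bad cubes is at most $C_d\eps+C\Delta'$.

Write $\kappa_1(x)$ for the conductance of $(x,x+e_1)$. If $s(x)=-1$, then $\kappa_1(x)=1$. If $s(x)=1$ and $x$ lies in no bad cube, then $\kappa_1(x)=q$. Since $\sqrt N\Delta'\to0$, we conclude that as $N\to\infty$
\begin{equation}\label{M1}
N^{-d}\,\E\sum_{x\in\Lambda_N}\big|\kappa_1(x)^{-1}-1_\A(x)\big|\le C_d\eps+1/q+o(1).
\end{equation}

\emph{The slope.} Take $X=\cD$ in \eqref{ent}. By Lemma \ref{coex}, \eqref{D} and Cauchy--Schwarz,
\begin{equation}\label{M2}
N^{-d}\,\E\sum_{x\in\Lambda_N}\big|\bar\eta_1(x)-h/\kappa_1(x)\big|\le C_d\sqrt\delta\,h_*+o(1).
\end{equation}
By \eqref{Ef} we have $\E_h[e^{\langle f,\eta-\bar\eta\rangle}|\kappa]=e^{\cE_f}\le e^{|f|^2/2}$. Apply \eqref{quad} and \eqref{ent} to the projection of $\eta_1-\bar\eta_1$ onto the functions which are constant on $\ell$-blocks. This gives
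\begin{equation}\label{M3}
N^{-d}\,\E\sum_{\ell\text{-blocks }Q}\Big|\sum_{x\in Q}(\eta_1-\bar\eta_1)(x)\Big|\le C_d\,\ell^{-d/2}+o(1).
\end{equation}
Finally, $\eta_1$ differs from $\nabla_1\phi$ by at most $1/L$, apart from noise on $O(N^{d-1})$ bonds. Combining \eqref{h} with \eqref{M1}--\eqref{M3},
\[
\E\Mis_{\ell,h_*}(\phi,\A)\le C_dh_*\big(\sqrt\delta+\eps+1/q\big)+C_d\,\ell^{-d/2}+o(1).
\]
We obtain \eqref{E3} by choosing $\delta$ small and $q$ large in terms of $d$, and then $\ell$ large in terms of $h_*$.
\end{proof}

\subsection{Step 2: Amplitude against perimeter}

\begin{lemma}\label{det}
There is $c=c(d,\ell,h_*)>0$ with the following property. Suppose that $1\le R\le cN$, that $\sum_{\Lambda_N}(\phi(x)-u\cdot x)^2\le R^2N^d$, and that $\A$ is an $(\ell,h_*)$-pattern of $\phi$. Then $\Per(\A)\ge cN^d/R$.
\end{lemma}

\begin{proof}
Let $\psi=\phi-u\cdot x$ and $j=\lceil300R/h_*\rceil$. Group the $\ell$-blocks into a grid of cubes $Q\subset\Lambda_N$ of side $j\ell$. There are $j$ possible offsets for this grid in direction $e_1$. For each of them the cubes cover at least half of $\Lambda_N$, provided $c$ is small.

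The sum $\sum_Q\nabla_1\psi$ telescopes to the values of $\psi$ on two layers, and different offsets use disjoint families of layers. Choose an offset whose layers carry at most $R^2N^d/j$ of $\sum\psi^2$. These layers contain at most $2N^d/j$ sites. By Cauchy--Schwarz,
\[
\sum_Q\Big|\sum_{x\in Q}(\nabla_1\phi(x)-t)\Big|\le3N^dR/j\le h_*N^d/100 .
\]
Since $\A$ is a pattern, it follows that $\sum_Q\big||\A\cap Q|-(t/h_*)|Q|\big|\le N^d/50$. As $\frac14\le t/h_*\le\frac34$, we get
\[
\sum_Q\min(|Q\cap\A|,|Q\setminus\A|)\ge N^d/8-N^d/50\ge N^d/10 .
\]
By the isoperimetric inequality in each $Q$, the left side is at most $C_d\,j\ell\Per(\A)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T2}.}
The upper bound in \eqref{a} is Theorem \ref{T1}. For a large constant $C_1$, let $\Omega$ be the event that
\[
\sum_{x\in\Lambda_N}(\phi(x)-u\cdot x)^2\le C_1N^{d+4/3}
\]
and that $\phi$ has an $(\ell,h_*)$-pattern of perimeter at most $C_1N^{d-2/3}$.

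Suppose that $\nu_{N,u}(\Omega^c)\ge\exp(-N^{d-2/3})$. By Theorem \ref{T1}, the conditioned law $\nu=\nu_{N,u}(\cdot|\Omega^c)$ satisfies $\Delta(\nu)\le C'N^{-2/3}$, with $C'$ independent of $C_1$. Apply Proposition \ref{trans} to $\nu$, sum \eqref{E1} over $l$, and use Markov's inequality. If $C_1$ is large, this gives $\nu(\Omega)>0$, which is absurd. Hence
\[
\nu_{N,u}(\Omega)\ge1-\exp(-N^{d-2/3}).
\]

On $\Omega$ the upper bounds in (i) and (ii) hold by definition. Lemma \ref{det}, with $R=\sqrt{C_1}N^{2/3}$, gives the lower bound in (ii). Next apply the lemma to the pattern provided by $\Omega$, with $R$ the maximum of $1$ and the root mean square in (i). It gives $cN^d/R\le C_1N^{d-2/3}$, which is the lower bound in (i).

Finally, apply Proposition \ref{trans} to $\nu=\nu_{N,u}$. By \eqref{E3}, with probability at least $\frac12$ the event $\Omega$ occurs and $\A$ is a pattern. In that case $\Per(\A)\ge cN^{d-2/3}$. By \eqref{E2},
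\[
\big(\sigma_N(u)-\sigma(u)\big)_++1/N\ge cN^{-2/3}.
\]
For large $N$ this is the lower bound in \eqref{a}. \qed

\end{document}
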